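\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{innercustomthm}{{\bf Theorem}}
\newenvironment{customthm}[1]{\renewcommand\theinnercustomthm{#1}\innercustomthm}{\endinnercustomthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\I}{\mathbb I}
\newcommand{\Ib}{\mathbb I_\bullet}
\newcommand{\Iw}{\mathbb I_\circ}
\newcommand{\A}{\mathcal A}
\newcommand{\f}{\mathbf f}
\newcommand{\U}{\mathbf U}
\newcommand{\Ud}{\dot{\mathbf U}}
\newcommand{\Uh}{\widehat{\mathbf U}}
\newcommand{\Ui}{\mathbf U^\imath}
\newcommand{\Uid}{\dot{\mathbf U}^\imath}
\newcommand{\ui}{\mathbf u^\imath}
\newcommand{\one}{\mathbf 1}
\newcommand{\g}{\mathfrak g}
\newcommand{\ks}{\mathfrak k_\zeta}
\newcommand{\Fr}{\mathrm{Fr}}
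\newcommand{\ad}{\operatorname{ad}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\la}{\lambda}
\newcommand{\ov}{\overline}
\newcommand{\qbinom}[2]{\begin{bmatrix}#1\\#2\end{bmatrix}}

\begin{document}

\title[Serre-Lusztig presentations and roots of unity]{Serre-Lusztig presentations and $\imath$quantum groups at roots of unity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Serre-Lusztig relations define Lusztig's integral form of a quantum group in every symmetrizable Kac-Moody type, and we deduce a presentation of the integral $\imath$quantum group of every Satake diagram. This yields a quantum Frobenius morphism for these $\imath$quantum groups at all roots of unity, with an explicit kernel. At even orders the image need not come from a symmetric pair: split $\imath$quantum groups map onto enveloping algebras of electrical Lie algebras. Finally we prove a Steinberg tensor product theorem, for all Satake diagrams at odd orders and for split diagrams also in the electrical case.
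\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}

Let $\f$ be one half of the quantum group $\U$ of a symmetrizable generalized Cartan matrix $(a_{ij})_{i,j\in\I}$. Over $\Q(q)$ it is defined by the $q$-Serre relations. Its integral form $\f_\A$ over $\A=\Z[q,q^{-1}]$ is defined instead as a subring, the one generated by the divided powers $\theta_i^{(n)}$. Lusztig \cite[7.1]{Lu93} showed that the elements
\begin{equation}\label{eq:S}
S_{i,j;n,m}=\sum_{r+s=m}(-1)^r q_i^{r(1-na_{ij}-m)}\,\theta_i^{(r)}\theta_j^{(n)}\theta_i^{(s)}
\qquad (i\ne j,\ n\ge1,\ m>-na_{ij})
\end{equation}
vanish in $\f_\A$. These are the Serre-Lusztig relations. The ring that they define is $\f_\A$ up to torsion, but torsion is exactly what matters when $q$ is specialized. In finite type, Lusztig \cite{Lu90} gave a presentation using all root vectors, and Takeuchi \cite{Ta83} gave one by simple root vectors for hyperalgebras of reductive groups, that is, at $q=1$.

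The $\imath$quantum groups $\Ui\subset\U$ of Letzter and Kolb \cite{Le99,Ko14} have modified integral forms $\Uid_\A$, generated by $\imath$divided powers \cite{BW18,BW21}. Chen, Lu and Wang \cite{CLW21} found Serre-Lusztig relations for $\Ui$. Integral forms and roots of unity were among their motivations, as roots of unity had been for Baseilhac and Vu \cite{BaV14} in the case of the $q$-Onsager algebra; see also \cite{BGV17}.

Lusztig's theory at roots of unity starts from the quantum Frobenius morphism \cite[Ch.~35]{Lu93} and the tensor product theorem \cite{Lu89}. Its extension to $\Ui$ is among the problems listed in \cite{Wa23}. For roots of unity of odd order, Bao and Sale \cite{BS21} constructed a Frobenius morphism and small $\imath$quantum groups, Bao and Song \cite{BSo22} obtained Frobenius splittings in quasi-split type, and Song and Zhang \cite{SZ26} studied the De Concini-Kac form. We know of no earlier presentation of $\f_\A$ in Kac-Moody generality or of $\Uid_\A$, no Frobenius morphism for $\Ui$ at even orders, and no tensor product theorem for $\Ui$.

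\subsection{Goal}

Our aim is to show that the Serre-Lusztig relations account for all relations over $\A$, and to build the Frobenius morphism and the tensor product theorem on this fact.

\subsection{Main results}

The first theorem is an integral version of the Gabber-Kac theorem.

\begin{customthm}{\bf A}[Theorem~\ref{thm:f}]
For every symmetrizable generalized Cartan matrix, the $\A$-algebra $\f_\A$ is presented by the generators $\theta_i^{(n)}$ and the relations
\[
\theta_i^{(0)}=1,\qquad \theta_i^{(a)}\theta_i^{(b)}=\qbinom{a+b}{a}_i\theta_i^{(a+b)},\qquad S_{i,j;n,m}=0 .
\]
\end{customthm}

From now on we also fix a Satake diagram $(\I=\Ib\sqcup\Iw,\tau)$ of Kac-Moody type, with the standard integral parameters of \S\ref{subsec:iQG}.

\begin{customthm}{\bf B}[Theorem~\ref{thm:Ui}]
The algebra $\Uid_\A$ is presented by its $\imath$divided powers and any lifts, by terms of lower degree, of the relations {\rm(R1)--(R3)} in \S\ref{subsec:presi}. Such lifts exist and can be chosen to involve at most two nodes of $\Iw$ each.

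In split type, the rank one relations and the Serre-Lusztig relations of \cite{CLW21} form a presentation once $q_j^n+q_j^{-n}$ $(n\ge1)$ is inverted for those $j$ with some $a_{ji}$ odd.
\end{customthm}

Let $\zeta\in\C$ be a root of unity, $\zeta_i$ the value of $q_i$ at $q=\zeta$, and $\ell_i$ the order of $\zeta_i^2$. Let $\g^*$ be the Kac-Moody algebra with Cartan matrix $a^*_{ij}=\ell_ja_{ij}/\ell_i$. The target of the Frobenius morphism is a quantum group of this type with parameters $\pm1$. All these parameters equal $1$ precisely when
\begin{equation}\label{eq:sign}
\text{no $\zeta_i$ has order congruent to $2$ modulo $4$.}
\end{equation}

\begin{customthm}{\bf C}[Theorems~\ref{thm:Fr}, \ref{thm:ker} and \ref{thm:image}]
The Frobenius morphism $\Fr$ exists for every Cartan datum and every $\zeta$. Its kernel on $\Uid_\zeta$ is generated by idempotents and by the Chevalley generators at the nodes with $\ell_i>1$.

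Under \eqref{eq:sign}, $\Fr(\Uid_\zeta)$ is a modified enveloping algebra of an explicit Lie subalgebra $\ks\subset\g^*$, and there is an Iwasawa decomposition $\g^*=\ks\oplus\mathfrak a\oplus\mathfrak n$. If the diagram is split and all $\ell_i$ are even, then $\ks$ has generators $u_i$ $(i\in\I)$ and defining relations
\begin{equation}\label{eq:el}
(\ad u_i)^{1-a^*_{ij}}(u_j)=2\,\delta_{a^*_{ij},-1}\,a^*_{ji}\,u_i\qquad(i\ne j).
\end{equation}
\end{customthm}

The relations \eqref{eq:el} define an \emph{electrical Lie algebra}. These algebras were introduced by Lam and Pylyavskyy \cite{LP15} in the study of resistor networks. Berenstein, Gainutdinov and Gorbounov \cite{BGG24} extended them to Kac-Moody type and embedded them in Kac-Moody algebras. Their embedding is, up to normalization, the one that the Frobenius morphism produces here.

Since $\Ui$ is only a coideal, two $\Ui$-modules have no tensor product in general. In Section~\ref{sec:St} we define a unital version $\Ui_\zeta$ of $\Uid_\zeta$, its Frobenius kernel $\ui$, and a $\Ui_\zeta$-module $N\boxtimes L$ for every $\ks$-module $N$ and $\Ui_\zeta$-module $L$.

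\begin{customthm}{\bf D}[Theorems~\ref{thm:St} and \ref{thm:finite}]
Assume that $\zeta$ has odd order, or that the diagram is split and \eqref{eq:sign} holds. The finite-dimensional simple $\Ui_\zeta$-modules are exactly the products $N\boxtimes L$ of finite-dimensional modules with $N$ simple over $\ks$ and $L$ simple over $\ui$.

In finite type $\ui$ is finite-dimensional, and these modules are parametrized by the pairs formed by a finite-dimensional simple $\ks$-module and a simple $\ui$-module.
\end{customthm}

\subsection{Our approach}

The usual proof of the Gabber-Kac theorem rests on the Casimir operator, which does not separate weights at roots of unity. We show instead that the Weyl module $V_\A(\la)$ is universal among integrable modules on which no Serre relation is imposed (Proposition~\ref{prop:key}). The universal map is built one Demazure module at a time, using Joseph's functor \cite{Jo85} and Kashiwara's string property \cite{Ka93}. The Serre-Lusztig relations enter only to make a certain module integrable.

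Bounding a maximal integrable module by Demazure modules is the strategy of Kumar and Mathieu \cite{Ku87,Ma88}. That integrability forces the Serre relations at generic $q$ was observed in \cite[Appendix~B]{KMPY96}.

Theorem~{\bf B} follows from Theorem~{\bf A} by a filtration argument, as in the work of Letzter and Kolb over $\Q(q)$. Theorem~{\bf C} needs in addition a rank one computation based on \cite{BeW18}. The same computation gives a coaction of $U(\ks)$ on $\Ui_\zeta$, and Clifford theory then gives Theorem~{\bf D}.

\subsection{Applications}

For the split pair $(\mathfrak{sl}_{2n+1},\mathfrak{so}_{2n+1})$ we have $\ks\cong\mathfrak{so}_{2n+1}$ when $\zeta$ has odd order. When $4$ divides the order, Theorem~{\bf C} and \cite{LP15} give $\ks\cong\mathfrak{sp}_{2n}$. Thus the Langlands dual appears, although $\U$ is simply laced.

For the $q$-Onsager algebra, the relations of \cite{CLW21} give a presentation over $\A$ itself. Here $\ks$ is the Onsager algebra at odd orders. At orders divisible by $4$ it is isomorphic to the positive part of $\widehat{\mathfrak{sl}}_2$.

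We do not determine the simple $\ui$-modules, so no character formula is obtained. Theorem~{\bf D} is also left open for non-split diagrams at even orders.

\subsection{Organization}

Section~\ref{sec:pre} fixes notation. Section~\ref{sec:key} proves the universal property of Weyl modules, and Section~\ref{sec:pres} derives Theorems~{\bf A} and {\bf B}. Theorems~{\bf C} and {\bf D} are proved in Sections~\ref{sec:Fr} and~\ref{sec:St}.

\section{Integral forms of quantum groups and $\imath$quantum groups}\label{sec:pre}

\subsection{Quantum groups}

We follow \cite{Lu93}. Fix an $X$-regular and $Y$-regular root datum of type $(\I,\cdot)$, with simple roots $\alpha_i\in X$ and simple coroots $h_i\in Y$. Put $q_i=q^{i\cdot i/2}$ and $\la_i=\langle h_i,\la\rangle$. The element $K_i\in\U$ acts on the weight $\la$ by $q_i^{\la_i}$, and
\[
\Delta(E_i)=E_i\otimes1+K_i\otimes E_i,\qquad \Delta(F_i)=1\otimes F_i+F_i\otimes K_i^{-1}.
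\]
We write $T_i$ for $T''_{i,1}$. The following relations hold in the modified form $\Ud_\A$:
\begin{align}
E_i^{(a)}E_i^{(b)}&=\qbinom{a+b}{a}_iE_i^{(a+b)},\qquad F_i^{(a)}F_i^{(b)}=\qbinom{a+b}{a}_iF_i^{(a+b)},\label{eq:r1}\\
E_i^{(a)}F_i^{(b)}\one_\la&=\sum_{t}\qbinom{a-b+\la_i}{t}_iF_i^{(b-t)}E_i^{(a-t)}\one_\la,\label{eq:r2}\\
F_i^{(b)}E_i^{(a)}\one_\la&=\sum_{t}\qbinom{b-a-\la_i}{t}_iE_i^{(a-t)}F_i^{(b-t)}\one_\la,\label{eq:r3}\\
E_i^{(a)}F_j^{(b)}&=F_j^{(b)}E_i^{(a)}\qquad(i\ne j).\label{eq:r4}
\end{align}
The triangular decomposition identifies $\Ud_\A\one_\la$ with $\f_\A\otimes\f_\A$, with the $F$'s on the left.

A subscript $R$ denotes base change to a commutative $\A$-algebra $R$. The algebra $\Uh_R=\prod_\la\Ud_R\one_\la$ acts on all weight modules. It contains the divided powers and all functions $X\to R$.

\subsection{The $\imath$quantum groups}\label{subsec:iQG}

Let $(\Ib,\tau)$ be an admissible pair \cite{Ko14}, with $\tau$ extended to an involution of the root datum. Let $w_\bullet$ be the longest element of the Weyl group of $\Ib$, and put
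\[
\theta=-w_\bullet\tau,\quad \breve X=\{\la-\theta\la\mid\la\in X\},\quad X_\imath=X/\breve X,\quad Y^\imath=Y^\theta .
\]
The class of $\la$ in $X_\imath$ is $\ov\la$. A node $i\in\Iw$ is \emph{split} if $\theta\alpha_i=-\alpha_i$. For such a node the parity of $\la_i$ depends only on $\ov\la$. The diagram is split if $\Ib=\emptyset$ and $\tau=\mathrm{id}$.

Choose $\varsigma_i\in\pm q^\Z$ for $i\in\Iw$, with $\varsigma_i=\varsigma_{\tau i}$ if $\langle h_i,\theta\alpha_i\rangle=0$, and $\varsigma_i=q_i^{-1}$ if $i$ is split. The algebra $\Ui$ is generated by $K_h$ $(h\in Y^\imath)$, by $E_j,F_j$ $(j\in\Ib)$, and by
\[
B_i=F_i+G_i,\qquad G_i=\varsigma_iT_{w_\bullet}(E_{\tau i})K_i^{-1}\qquad(i\in\Iw).
\]
For $\eta\in X_\imath$ let $\one_\eta=\sum_{\ov\la=\eta}\one_\la$. The modified form is $\Uid=\bigoplus_\eta\Ui\one_\eta\subset\Uh_{\Q(q)}$.

\subsection{The $\imath$divided powers}

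For $j\in\Ib$ put $B_j^{(n)}=F_j^{(n)}$. For a non-split node $i\in\Iw$ put
\begin{equation}\label{eq:nonsplit}
B_i^{(n)}=\sum_{a=0}^nq_i^{-a(n-a)}G_i^{(a)}F_i^{(n-a)}.
\end{equation}
This element lies in $\Ui$. It equals $B_i^n/[n]_i!$ if $\tau i\neq i$; for $\tau i=i$ see \cite[\S5]{BW21} or \cite[\S5.2]{CLW21}. It is integral, because $G_i^{(a)}\in\pm q^\Z T_{w_\bullet}(E_{\tau i}^{(a)})K_i^{-a}$.

For a split node $i$ and $p\in\{0,1\}$, define polynomials $B^{(n)}_{i,p}$ in $B_i$ by $B^{(0)}_{i,p}=1$ and
\[
B_iB_{i,p}^{(n)}=[n+1]_iB_{i,p}^{(n+1)}+\begin{cases}[n]_iB_{i,p}^{(n-1)}&\text{if }n\equiv p\pmod 2,\\0&\text{otherwise.}\end{cases}
\]
We define $B_i^{(n)}\in\Uh_{\Q(q)}$ by $B_i^{(n)}\one_\la=B_{i,p}^{(n)}\one_\la$ with $p\equiv\la_i$.

We need the following consequence of \cite[Propositions 2.8, 3.5]{BeW18}, which are reproduced in \cite[\S4.2]{CLW21}. If $\la_i=2y-p$ with $y\in\Z$, then
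\begin{equation}\label{eq:BeW}
B_{i,p}^{(n)}\one_\la=\sum_{a+b+2c=n}q_i^{z-2(a+c)y}\qbinom{x-y}{c}_{q_i^2}E_i^{(a)}F_i^{(b)}\one_\la ,
\end{equation}
where the integers $x,z$ depend only on $n,p,a,c$. The coefficients of $F_i^{(n)}\one_\la$, of $E_i^{(n)}\one_\la$ and, for $n=2m$, of $\one_\la$ are respectively
\begin{equation}\label{eq:coef}
1,\qquad q_i^{-n(n+\la_i)},\qquad q_i^{2m(p-y)-m}\qbinom{-y}{m}_{q_i^2}.
\end{equation}
In particular $B_i^{(n)}$ is integral. The coefficients on both sides of \eqref{eq:BeW} are Laurent polynomials in $q_i^{\la_i}$, so the formula also holds for $y\in\frac12+\Z$.

\begin{lem}\label{lem:parity}
Let $i$ be split and $\A_i=\A[(q_i^k+q_i^{-k})^{-1}\mid k\ge1]$. Then
$B_{i,1-p}^{(n)}\in B_{i,p}^{(n)}+\sum_{k<n}\A_iB_{i,p}^{(k)}$.
\end{lem}

\begin{proof}
For $w\in\frac12+\Z$ we have $\qbinom{w}{c}_{q_i^2}=\prod_{k=1}^c[2w-2k+2]_i/[2k]_i$. Factor this into cyclotomic polynomials $\Phi_d(q_i^2)$ with $d>1$. For odd $d$, the factor occurs $\lfloor c/d\rfloor$ times in the denominator and at least as often in the numerator. For even $d$ it divides $q_i^d+1$. So all coefficients in \eqref{eq:BeW} lie in $\A_i$, whatever the parity of $\la_i$.

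Now apply the two families to the highest weight vector $v$ of a Verma module. Each is related to $\{F_i^{(k)}v\}$ by a unitriangular matrix over $\A_i$.
\end{proof}

\subsection{The algebra $\Uid_\A$}

Let $\Uid_\A$ be the $\A$-algebra generated by the $B_k^{(n)}\one_\eta$ $(k\in\I)$ and $E_j^{(n)}\one_\eta$ $(j\in\Ib)$. Give $B_k^{(n)}$ and $F_k^{(n)}$ \emph{degree} $n$ for $k\in\Iw$. The generators at nodes of $\Ib$ have degree $0$.

Let $M(\la)$ be the quotient of $\Ud_\A\one_\la$ by the left ideal generated by all $x^+\one_\la$, with $x\in\f_\A$ homogeneous of weight not supported on $\Ib$. Let $m_\la$ be its generator. The triangular decomposition gives $M(\la)\cong\f_\A\otimes\f_{\bullet,\A}$, where $\f_\bullet$ is attached to $\Ib$. This module is graded by degree.

\begin{lem}\label{lem:Iw}
The map $\Uid_\A\one_{\ov\la}\to M(\la)$, $u\mapsto um_\la$, is bijective. For $\Ib\subset J\subset\I$, the monomials of degree $\le d$ in the generators at nodes of $J$ map to a spanning set of the part of $M(\la)$ of degree $\le d$ and weight in $\la+\Z J$.
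\end{lem}

\begin{proof}
Injectivity holds over $\Q(q)$; see \cite[Lemma~3.22]{BW18} and \cite[Proposition~3.1.2]{Wat24}. The part of weight in $\la+\Z J$ is stable under the generators at nodes of $J$. On it, $B_k^{(n)}$ acts as $F_k^{(n)}$ plus operators of lower degree. Induction on $d$ gives the second assertion, and the case $J=\I$ gives surjectivity.
\end{proof}

It follows that $\Uid_\A=\Uid\cap\Uh_\A$, which is the integral form of \cite{BW18,BW21}. It also follows that $\Uid_R$ embeds in $\Uh_R$ for every $R$.

\section{A key extension property}\label{sec:key}

A \emph{weak module} is an $X$-graded $\A$-module with operators $E_i^{(n)},F_i^{(n)}$ of weights $\pm n\alpha_i$, equal to the identity for $n=0$, which satisfy \eqref{eq:r1}--\eqref{eq:r4}. It may have torsion, and no Serre relation is assumed. It is \emph{integrable} if each vector is killed by $E_i^{(n)}$ and $F_i^{(n)}$ for $n\gg0$. An \emph{$i$-module} is the same structure for a single node $i$.

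\subsection{Rank one}

\begin{lem}\label{lem:sl2}
Let $x$ be a vector of weight $\mu$ in an integrable $i$-module, and let $p\ge0$. If $E_i^{(a)}x=0$ for all $a>p$, then $F_i^{(b)}x=0$ for all $b>p+\mu_i$.
\end{lem}

\begin{proof}
Assume $x\ne0$. Let $b$ be maximal with $y=F_i^{(b)}x\ne0$, and suppose $b>p+\mu_i$. Put $k=2b-\mu_i$, so that $k-b>p$. By \eqref{eq:r2}, $E_i^{(k)}y=0$. On the other hand, $y$ has $h_i$-weight $-k$ and is killed by $F_i^{(c)}$ for all $c>0$. So \eqref{eq:r3} gives $y=F_i^{(k)}E_i^{(k)}y=0$, a contradiction.
\end{proof}

Fix $i$ and $d\ge0$. Let $\mathcal C_d$ be the category of $i$-modules whose weights satisfy $|\mu_i|\le d$. Forgetting the $F_i^{(n)}$ is a functor from $\mathcal C_d$ to graded modules over the divided powers of $E_i$. It has a left adjoint $D$: induce, and divide by the submodule generated by the weight spaces with $|\mu_i|>d$. As a left adjoint, $D$ is right exact.

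For $0\le\mu_i\le d$, let $W(\mu)\in\mathcal C_d$ be the Weyl module with highest weight vector $v$ and basis $F_i^{(b)}v$, $0\le b\le\mu_i$.

\begin{lem}\label{lem:D}
The natural maps $D(\A v)\to W(\mu)$ and $D(W(\mu))\to W(\mu)$ are isomorphisms.
\end{lem}

\begin{proof}
Let $N\in\mathcal C_d$, and let $\phi$ be a graded map from $\A v$ or from $W(\mu)$ to $N$ which commutes with all $E_i^{(a)}$. We must show that $\phi$ is the restriction of a unique map of $i$-modules $W(\mu)\to N$. Uniqueness is clear.

In the first case, Lemma~\ref{lem:sl2} with $p=0$ shows that $\phi(v)$ satisfies the defining relations of $v$.

In the second case let $u=F_i^{(\mu_i)}v$. The module $W(\mu)$ is spanned by the $E_i^{(a)}u$. It is presented by the relations $E_i^{(a)}u=0$ $(a>\mu_i)$ and $F_i^{(b)}u=0$ $(b>0)$. The vector $\phi(u)$ satisfies the first family of relations. By Lemma~\ref{lem:sl2} with $p=\mu_i$ it satisfies the second.
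\end{proof}

\subsection{Demazure modules}

Let $\la$ be dominant. Let $V_\A(\la)$ be the integral form of the simple module with highest weight vector $v_\la$, and let $\mathbf B$ be its canonical basis. For each $i$, the crystal structure divides $\mathbf B$ into $i$-strings. We use two known facts.

\begin{enumerate}
\item[(a)] \cite[\S3.2 and Proposition~3.3.5]{Ka93} The Demazure module $\U^+v_{w\la}$ is spanned by a finite subset $\mathbf B_w\subset\mathbf B$. An $i$-string meets $\mathbf B_w$ in the empty set, in its highest element, or in the whole string. The union of the $i$-strings meeting $\mathbf B_w$ is $\mathbf B_{w'}$, where $w'$ is the longer of $w$ and $s_iw$. The span of $\mathbf B_{w'}$ is stable under $F_i$.
\item[(b)] \cite[27.1.7--27.1.8]{Lu93}, applied to the node $i$. The $i$-strings with at least $m$ elements span an $i$-submodule. Modulo the longer strings, each string with exactly $m$ elements is the standard basis of a Weyl subm odule $W(\mu)$.
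\end{enumerate}
Let $V_w$ be the $\A$-span of $\mathbf B_w$. It is stable under all $E_j^{(a)}$.

\begin{prop}\label{prop:key}
Let $N$ be an integrable weak module and let $\la$ be dominant. If $x\in N_\la$ is killed by all $E_j^{(a)}$ with $a>0$, then there is a map of weak modules $V_\A(\la)\to N$ sending $v_\la$ to $x$.
\end{prop}

\begin{proof}
Let $\phi:V_w\to N$ be a graded map commuting with all $E_j^{(a)}$. Let $i$ and $w'$ be as in (a).

{\bf Claim.} The map $\phi$ extends to a graded map $V_{w'}\to N$ commuting with all $E_j^{(a)}$ and with all $F_i^{(b)}$.

The $i$-module $N'=\sum_bF_i^{(b)}\phi(V_w)$ has finitely many weights, since $N$ is integrable. Choose $d$ such that $N'$ and $V_{w'}$ lie in $\mathcal C_d$.

List the strings of $\mathbf B_{w'}$ by decreasing length. Let $P_k$ be the span of the first $k$ strings, and put $Q_k=P_k\cap V_w$. By (a) and (b), $P_k$ is an $i$-module and $P_k/P_{k-1}$ is a Weyl module. Moreover $Q_k/Q_{k-1}$ is either its highest weight line or all of it. We have a commutative diagram with exact rows
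\[
\begin{array}{ccccccccc}
&&D(Q_{k-1})&\to&D(Q_k)&\to&D(Q_k/Q_{k-1})&\to&0\\
&&\downarrow&&\downarrow&&\downarrow\\
0&\to&P_{k-1}&\to&P_k&\to&P_k/P_{k-1}&\to&0 .
\end{array}
\]
The right arrow is bijective by Lemma~\ref{lem:D}. By induction on $k$, so is the middle one. Hence $D(V_w)\cong V_{w'}$. Thus $V_{w'}=\sum_bF_i^{(b)}V_w$, and $\phi$ extends to a map of $i$-modules $V_{w'}\to N'$. For $j\ne i$ and $y\in V_w$, relation \eqref{eq:r4} gives
\[
\phi(E_j^{(a)}F_i^{(b)}y)=F_i^{(b)}\phi(E_j^{(a)}y)=E_j^{(a)}\phi(F_i^{(b)}y).
\]
This proves the Claim.

Start from the map $v_\la\mapsto x$ on $V_1=\A v_\la$. Apply the Claim along a sequence of nodes in which every node occurs infinitely often. The union of the resulting Demazure modules is stable under all $F_i^{(b)}$, so it is $V_\A(\la)$. The limit map commutes with all the operators.
\end{proof}

\section{Serre-Lusztig presentations}\label{sec:pres}

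\subsection{The presentation of $\f_\A$}

Let $\widehat\f$ be the $\A$-subalgebra generated by the divided powers in the free $\Q(q)$-algebra on the $\theta_i$. The words $\theta_{i_1}^{(n_1)}\cdots\theta_{i_k}^{(n_k)}$ with all $n_t>0$ and $i_t\ne i_{t+1}$ form a basis. So $\widehat\f$ is presented by the rank one relations of Theorem~{\bf A}.

Let $\mathcal I\subset\widehat\f$ be the ideal generated by the elements \eqref{eq:S}, and let $\pi:\widehat\f\to\f_\A$ be the natural surjection. Then $\pi(\mathcal I)=0$. Since $\f_\A$ does not depend on the root datum, we may assume in this subsection that $X$ contains fundamental weights.

For $i\ne j$ and $n\ge0$, let $\mathcal F_{i,j;n}\subset\widehat\f$ be the span of all $\theta_i^{(r)}\theta_j^{(n)}\theta_i^{(s)}$.

\begin{lem}\label{lem:two}
Modulo $\mathcal I$, the module $\mathcal F_{i,j;n}$ is spanned by the monomials with $r\le-na_{ij}$. Moreover $\mathcal F_{i,j;n}\cap\ker\pi\subset\mathcal I$.
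\end{lem}

\begin{proof}
The case $n=0$ is clear. Let $n\ge1$ and $c=-na_{ij}$. For $m>c$, the element $S_{i,j;n,m}\theta_i^{(s)}$ is a unit times $\theta_i^{(m)}\theta_j^{(n)}\theta_i^{(s)}$, plus monomials with $r<m$. This gives the first assertion.

It remains to show that the monomials with $r\le c$ are linearly independent in $\f$. Suppose there is a homogeneous relation among them, and let $(r,s)$ index its term with largest $r$. Apply the relation to $v_\la$, where $\la$ is dominant with $\la_i=s$ and $\la_j\ge n$. All other terms vanish, so $F_i^{(r)}F_j^{(n)}F_i^{(s)}v_\la=0$. Hence $F_i^{(c)}F_j^{(n)}F_i^{(s)}v_\la=0$.

Now $T_iv_\la$ is proportional to $F_i^{(s)}v_\la$, which is killed by $F_i$. Also, by \cite[37.1.3]{Lu93},
\begin{equation}\label{eq:T}
T_i(F_j^{(n)})=\sum_{a+b=c}(-q_i)^aF_i^{(a)}F_j^{(n)}F_i^{(b)}.
\end{equation}
Therefore $T_i(F_j^{(n)}v_\la)=0$. This is impossible, because $F_j^{(n)}v_\la\ne0$.
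\end{proof}

\begin{thm}\label{thm:f}
The map $\pi$ induces an isomorphism $\widehat\f/\mathcal I\cong\f_\A$.
\end{thm}

\begin{proof}
Let $\la$ be dominant. The free algebra is the Verma module, with highest weight vector $v$ of weight $\la$, over the quantum group without Serre relations. By \eqref{eq:r2} and \eqref{eq:r4}, the lattice $\widehat\f v$ is a weak module. We write $x^-$ for the operator of left multiplication by $x\in\widehat\f$.

We first show that $\mathcal Iv$ is a submodule. Let $S=S_{i,j;n,m}$. Using only \eqref{eq:r2} and \eqref{eq:r4}, we can write
\[
E_k^{(a)}S^-\one_\mu=\sum_bx_b^-E_k^{(b)}\one_\mu ,
\]
where each $x_b$ lies in $\mathcal F_{i,j;n'}$ for some $n'\le n$. The same identity holds in $\Ud_\A$, where the left side is zero. The triangular decomposition gives $\pi(x_b)=0$, so $x_b\in\mathcal I$ by Lemma~\ref{lem:two}. For monomials $x,y$, we can therefore move $E_k^{(a)}$ through $x^-$ and then through $S^-$ to obtain $E_k^{(a)}(xSy)v\in\mathcal Iv$.

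The sum of the $\widehat\f\,\theta_i^{(b)}v$, over all $i$ and all $b>\la_i$, is also a submodule. Indeed,
\[
E_i^{(a)}F_i^{(b)}v=\qbinom{a-b+\la_i}{a}_iF_i^{(b-a)}v,
\]
and the coefficient vanishes when $b-a\le\la_i<b$.

Let $N$ be the quotient of $\widehat\f v$ by these two submodules. It is a weak module, and we check that it is integrable. The condition on the $E_i^{(a)}$ holds for weight reasons. For $j\ne i$, Lemma~\ref{lem:two} gives
\[
\theta_i^{(m)}\theta_j^{(n)}\in\mathcal I+\sum_{s\ge m+na_{ij}}\widehat\f\,\theta_i^{(s)}.
\]
So the vectors killed by $F_i^{(m)}$ for $m\gg0$ form an $\widehat\f$-submodule of $N$. It contains $v$, so it is all of $N$.

Proposition~\ref{prop:key} now gives an $\widehat\f$-linear map $V_\A(\la)\to N$ with $v_\la\mapsto v$. It is inverse to the natural map $N\to V_\A(\la)$.

Finally, given $\nu=\sum_i n_i\alpha_i$, choose $\la$ with $\la_i\ge n_i$ for all $i$. Then $N_{\la-\nu}=(\widehat\f/\mathcal I)_\nu$ and $V_\A(\la)_{\la-\nu}=(\f_\A)_\nu$. The theorem follows.
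\end{proof}

Combining this with the triangular decomposition, we see that $\Ud_\A$ is presented by the weight relations, \eqref{eq:r1}--\eqref{eq:r4}, and the Serre-Lusztig relations for the $E$'s and for the $F$'s.

\subsection{The presentation of $\Uid_\A$}\label{subsec:presi}

Let $\mathcal P$ be the path algebra over $\A$ with vertex set $X_\imath$ and arrows
\[
B_k^{(n)}\one_\eta:\eta\to\eta-n\ov\alpha_k\quad(k\in\I),\qquad E_j^{(n)}\one_\eta:\eta\to\eta+n\ov\alpha_j\quad(j\in\Ib),
\]
for $n\ge1$. It is graded by degree. Consider the following homogeneous relations at every vertex.
\begin{enumerate}
\item[(R1)] The rule \eqref{eq:r1}, for each family $B_k^{(n)}$ and each family $E_j^{(n)}$.
\item[(R2)] The relations \eqref{eq:S} among the $B$'s, and among the $E$'s.
\item[(R3)] The relations \eqref{eq:r2} and \eqref{eq:r4}, with $B$ in place of $F$, whenever the index of $E$ lies in $\Ib$.
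\end{enumerate}
A \emph{lift} over $R$ of such a relation $\rho$ is an element $\rho+\rho'$ of the kernel of $\mathcal P_R\to\Uid_R$, where $\rho'$ has lower degree than $\rho$.

In split type the following relations are proved in \cite[Theorem~D]{CLW21}. For $i\ne j$, parities $p,t$, and $k=m+na_{ij}>0$,
\begin{equation}\label{eq:CLW}
\sum_{r+s+2u=m}(-1)^rq_i^{(1-k)(r+u)}c_{r,u}\,B_{i,p}^{(r)}B_{j,t}^{(n)}B_{i,p+na_{ij}}^{(s)}=0 .
\end{equation}
Here parities are read modulo $2$. With $\epsilon=(-1)^{r+p+1}$, the coefficient $c_{r,u}$ is $q_i^{-\epsilon u}\qbinom{(k-1)/2}{u}_{q_i^2}$ for odd $k$ and $\qbinom{(k-1+\epsilon)/2}{u}_{q_i^2}$ for even $k$.

At the vertex $\ov\la$ we take $p\equiv\la_i+na_{ij}$ and $t\equiv\la_j$. The two outer factors are then generators of $\Uid_\A$. So is the middle factor, unless $sa_{ji}$ is odd. In that case it has the wrong parity and need not be integral, since $B^{(2)}_{j,0}-B^{(2)}_{j,1}=1/[2]_j$. We then expand it by Lemma~\ref{lem:parity}.

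\begin{thm}\label{thm:Ui}
\begin{enumerate}
\item Each relation in {\rm(R1)--(R3)} has a lift over $\A$ involving only its own nodes and those of $\Ib$.
\item For every $R$, any choice of lifts over $R$ generates the kernel of $\mathcal P_R\to\Uid_R$.
\item Suppose the diagram is split, and $R$ is an $\A_j$-algebra whenever some $a_{ji}$ is odd. Then $\Uid_R$ is presented by the multiplication rules of the polynomials $B_{i,p}^{(n)}$, for each $i$ and $p$, together with \eqref{eq:CLW}.
\end{enumerate}
\end{thm}

\begin{proof}
(1) Let $\rho$ be a relation of degree $d$ at $\ov\la$. The degree $d$ part of $\rho m_\la$ vanishes, because the relation holds with $F$ in place of $B$. By Lemma~\ref{lem:Iw} there is $\rho'$ of lower degree, at the permitted nodes, with $(\rho+\rho')m_\la=0$. By the same lemma $\rho+\rho'$ vanishes in $\Uid_\A$.

(2) Let $Q$ be the quotient of $\mathcal P_R$ by the lifts, filtered by degree. The relations (R1)--(R3) hold in $\operatorname{gr}Q$. By (R1), (R2) and Theorem~\ref{thm:f}, multiplying a monomial in the $B$'s by a monomial in the $E$'s defines a linear map
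\[
\f_R\otimes\f_{\bullet,R}\longrightarrow\operatorname{gr}Q\one_{\ov\la}.
\]
By (R3) this map is surjective. Its composite with $\operatorname{gr}Q\one_{\ov\la}\to M(\la)_R$ is the identity of $\f_R\otimes\f_{\bullet,R}$. Hence $Q\one_{\ov\la}\to M(\la)_R$ is bijective, and (2) follows from Lemma~\ref{lem:Iw}.

(3) In split type (R3) is empty, and the multiplication rules lift (R1). Since $c_{r,0}=1$, Lemma~\ref{lem:parity} shows that \eqref{eq:CLW} lifts (R2) over $R$.
\end{proof}

\section{The quantum Frobenius morphism}\label{sec:Fr}

A subscript $\zeta$ denotes base change to $\C$ along $q\mapsto\zeta$.

\subsection{Quantum groups}

The dual root datum \cite[2.2.4--2.2.5]{Lu93} has Cartan datum $\ell_i\ell_j(i\cdot j)$, simple roots $\ell_i\alpha_i$, simple coroots $h_i^*=h_i/\ell_i$, and weight lattice
\[
X^*=\{\la\in X\mid\la_i\in\ell_i\Z\text{ for all }i\}.
\]
Objects attached to it carry a star. Put $\varepsilon_i=\zeta_i^{\ell_i}=\pm1$. The parameters of $\Ud^*_\zeta$ are $\zeta_i^*=\varepsilon_i^{\ell_i}$. Since $\varepsilon_i=-1$ whenever $\ell_i$ is even, we always have
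\begin{equation}\label{eq:eps}
(-1)^{\ell_i}\varepsilon_i=-\zeta_i^* .
\end{equation}

The map in the next theorem is Lusztig's. He constructed it under restrictions on $\ell_i$ and on the Dynkin diagram \cite[35.1.2]{Lu93}, and further cases are treated in \cite{Mc10,Len16}. Theorem~{\bf A} gives it without any restriction.

\begin{thm}\label{thm:Fr}
There is a surjective homomorphism $\Fr:\f_\zeta\to\f_\zeta^*$ sending $\theta_i^{(n)}$ to $\theta_i^{(n/\ell_i)}$ if $\ell_i\mid n$, and to $0$ otherwise. Its kernel is generated by the $\theta_i$ with $\ell_i>1$.

The same rule for the $E$'s and $F$'s, with $\one_\la\mapsto0$ for $\la\notin X^*$, defines a homomorphism $\Fr:\Ud_\zeta\to\Ud_\zeta^*$, and $\Fr\circ T_i=T_i^*\circ\Fr$.
\end{thm}

\begin{proof}
If $\ell_i\nmid n$, then $[n]_i\ne0$ at $\zeta$, so $\theta_i^{(n)}$ is a multiple of $\theta_i$. Dividing by the stated ideal therefore amounts to deleting these generators from the presentation in Theorem~{\bf A}. We show that what remains is the presentation of $\f^*_\zeta$.

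By \cite[34.1.2]{Lu93}, the value of $\qbinom{\ell_ia}{t}_i$ at $\zeta$ is $0$ if $\ell_i\nmid t$, and is $\qbinom{a}{t/\ell_i}_{\zeta_i^*}$ otherwise. So the rank one relations become trivial or turn into those of $\f_\zeta^*$.

The relation $S_{i,j;n,m}$ becomes trivial unless $n=\ell_jn'$ and $m=\ell_im'$. In that case the condition $m>-na_{ij}$ reads $m'>-n'a_{ij}^*$. By \eqref{eq:eps}, the term with $r=\ell_ir'$ has coefficient
\[
\big((-1)^{\ell_i}\varepsilon_i\big)^{r'}(\zeta_i^*)^{-r'(n'a_{ij}^*+m')}=(-1)^{r'}(\zeta_i^*)^{r'(1-n'a_{ij}^*-m')}.
\]
So this relation turns into $S^*_{i,j;n',m'}$. This proves the assertions about $\f_\zeta$.

The same binomial identity shows that \eqref{eq:r2} and \eqref{eq:r3} are preserved, which gives $\Fr$ on $\Ud_\zeta$. The compatibility with $T_i$ is checked on generators. For $F_j^{(n)}$ it follows from \eqref{eq:T} and \eqref{eq:eps}, and the other formulas of \cite[37.1.3]{Lu93} are handled by \eqref{eq:eps} in the same way.
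\end{proof}

We extend $\Fr$ to a map $\Uh_\zeta\to\Uh^*_\zeta$. Let $\delta=(\Fr\otimes1)\Delta$, regarded as an action of $\Uh_\zeta$ on $N\otimes M$ for all weight modules $N$ of $\Ud^*_\zeta$ and $M$ of $\Ud_\zeta$. We claim that
\begin{equation}\label{eq:dT}
\delta\circ T_i=(T_i^*\otimes T_i)\circ\delta .
\end{equation}
By \cite[5.3.1 and 37.3.2]{Lu93}, $(T_i^{-1}\otimes T_i^{-1})\Delta T_i$ is conjugate to $\Delta$ by a series $\sum_nc_nF_i^{(n)}\otimes E_i^{(n)}$ with $c_0=1$ and $c_n\in\pm q^\Z\prod_{a=1}^n(q_i^a-q_i^{-a})$. The inverse series has the same form. The terms with $n\ge\ell_i$ vanish at $\zeta$, and $\Fr\otimes1$ kills those with $0<n<\ell_i$. This proves \eqref{eq:dT}.

\subsection{The kernel on $\Uid_\zeta$}

\begin{thm}\label{thm:ker}
The kernel of $\Fr$ on $\Uid_\zeta$ is the ideal $\mathcal J$ generated by the $\one_\eta$ with $\eta\notin\ov{X^*}$, and by the elements
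\[
B_k^{(1)}\one_\eta\quad(k\in\I,\ \ell_k>1),\qquad E_j\one_\eta\quad(j\in\Ib,\ \ell_j>1).
\]
For $\la\in X^*$, acting on $m^*_\la$ gives a bijection $\Fr(\Uid_\zeta\one_{\ov\la})\to M^*(\la)_\zeta$.
\end{thm}

\begin{proof}
We have $\Fr(\mathcal J)=0$, because $\ell_{\tau k}=\ell_k$ and $\Fr$ commutes with $T_{w_\bullet}$.

Let $\la\in X^*$. The map $M(\la)_\zeta\to M^*(\la)_\zeta$ induced by $\Fr$ is $\Fr\otimes\Fr$ on $\f_\zeta\otimes\f_{\bullet,\zeta}$, so it is surjective. By Theorem~\ref{thm:Fr}, its kernel is spanned by the monomials having a factor $F_k$ with $\ell_k>1$ or a factor $E_j$ with $\ell_j>1$.

Suppose $u\in\Uid_\zeta\one_{\ov\la}$ and $\Fr(u)m_\la^*=0$. The top degree part of $um_\la$ is a combination of such monomials. Replace $F$ by $B$ in this combination. This gives $u'\in\mathcal J$ such that $(u-u')m_\la$ has lower degree and still lies in the kernel. By induction and Lemma~\ref{lem:Iw}, we get $u\in\mathcal J$. Both assertions follow.
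\end{proof}

\subsection{Rank one formulas}

\emph{From now on we assume \eqref{eq:sign}.} Then $\Ud_\zeta^*$ is the modified enveloping algebra of $\g^*$; see \cite[33.1]{Lu93}. We denote the Chevalley generators of $\g^*$ by $e_i,f_i$. Its Cartan subalgebra is $Y_\C=Y\otimes\C$.

Call $x\in\Uh_\zeta$ \emph{coinvariant} if $\delta(x)=1\otimes x$. Functions on $X/X^*$ are coinvariant. So are $F_i$ and $E_iK_i^{-1}$ when $\ell_i>1$. Put $\sigma_i=K_i^{\ell_i}$. It equals $1$ for odd $\ell_i$, and it is the function $\la\mapsto(-1)^{\la_i}$ for even $\ell_i$. In both cases it is coinvariant. The coproduct formulas for divided powers give
\begin{equation}\label{eq:dEF}
\delta(E_i^{(\ell_i)})=e_i\otimes1+1\otimes E_i^{(\ell_i)},\qquad
\delta(F_i^{(\ell_i)})=f_i\otimes\sigma_i+1\otimes F_i^{(\ell_i)} .
\end{equation}

For a split node $i$, define $x_i\in\Uh_\zeta$ and $\kappa_i\in\C$ by
\[
(x_i,\kappa_i)=\begin{cases}\big(B_{i,0}^{(\ell_i)},\ 0\big)&\text{if $\ell_i$ is odd},\\[2pt]
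\big(\sigma_iB_i^{(\ell_i)},\ (-\zeta_i)^{-\ell_i/2}\big)&\text{if $\ell_i$ is even},\end{cases}
\]
and put $b_i=f_i+e_i-\kappa_ih_i^*$. For odd $\ell_i$, Lemma~\ref{lem:parity} shows that $x_i\one_\eta$ is a well-defined element of $\Uid_\zeta$. For even $\ell_i$ we have $\kappa_i^2=-1$, so $b_i$ is a \emph{nilpotent} element of the $\mathfrak{sl}_2$ at the node $i$.

\begin{prop}\label{prop:rk1}
For a split node $i$ we have $\delta(x_i)=b_i\otimes1+1\otimes x_i$.
\end{prop}

\begin{proof}
We drop the index $i$, except in $\la_i$, and use \eqref{eq:BeW} with $n=\ell$.

Consider a term with $a,b,2c<\ell$. The expression $q^{-2cy}\qbinom{x-y}{c}_{q^2}$ is a polynomial in $q^{-4y}$ with denominator $\prod_{k=1}^c(q^{4k}-1)$. This denominator does not vanish at $\zeta$. So the term specializes to $(EK^{-1})^aF^b$ times a function of $\la_i$ modulo $\ell$. Here we use that $p$ is constant for odd $\ell$, and is determined by $\la_i$ modulo $\ell$ for even $\ell$. All these terms are therefore coinvariant.

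If $\ell$ is odd, the remaining terms are $F^{(\ell)}+E^{(\ell)}$ by \eqref{eq:coef}, and \eqref{eq:dEF} gives the result.

Let $\ell=2m$, so that $\zeta^{2m}=-1$. By \eqref{eq:coef}, the coefficient of $E^{(\ell)}$ is $(-1)^{\la_i}$. Since $\zeta^4$ has order $m$, the $q$-Lucas theorem gives $\qbinom{w}{m}_{\zeta^2}=(-1)^{w+m}\lfloor w/m\rfloor$ for $w\in\Z$. Hence the term with $c=m$ is
\[
(-1)^{p+y}\zeta^{-m}\cdot(-1)^{y+m}\lfloor-y/m\rfloor=(-1)^{\la_i}\kappa\,\lfloor-\la_i/\ell\rfloor .
\]
Let $\varphi$ be the function $\la\mapsto\lfloor-\la_i/\ell\rfloor$. We have shown that
\[
x=\sigma F^{(\ell)}+E^{(\ell)}+\kappa\varphi+(\text{a coinvariant element}).
\]
Since $\delta(\varphi)=-h^*\otimes1+1\otimes\varphi$, the result follows from \eqref{eq:dEF}.
\end{proof}

Taking the trivial module as second factor, we obtain $\Fr(x_i)\in b_i+\C$.

For a non-split node $i\in\Iw$, put $x_i=B_i^{(\ell_i)}$ and $b_i=\Fr(x_i)$. By \eqref{eq:nonsplit} and Theorem~\ref{thm:Fr},
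\[
b_i=f_i+c_iT^*_{w_\bullet}(e_{\tau i})\in\g^*,\qquad
c_i=\varsigma_i(\zeta)^{\ell_i}\,\zeta_i^{-\langle h_i,w_\bullet\alpha_{\tau i}\rangle\ell_i(\ell_i-1)/2}.
\]

\subsection{The image}

Let $\ks\subset\g^*$ be the Lie subalgebra generated by $Y^\imath_\C$, by $e_j,f_j$ $(j\in\Ib)$, and by the $b_i$ $(i\in\Iw)$. Let $\mathfrak a$ be the $(-1)$-eigenspace of $\theta$ on $Y_\C$. Let $\mathfrak n$ be the sum of the positive root spaces of $\g^*$ whose roots are not supported on $\Ib$.

\begin{thm}\label{thm:image}
We have
\[
\Fr(\Uid_\zeta)=\bigoplus_{\eta\in\ov{X^*}}U(\ks)\one_\eta,\qquad \g^*=\ks\oplus\mathfrak a\oplus\mathfrak n .
\]
If the diagram is split and all $\ell_i$ are even, then $\ks$ is presented by the generators $u_i=\sqrt{-1}\,\kappa_ib_i$ and the relations \eqref{eq:el}.
\end{thm}

\begin{proof}
The algebra $\f_\zeta$ is generated by the $\theta_k$ and $\theta_k^{(\ell_k)}$. By induction on degree and Lemma~\ref{lem:Iw}, $\Uid_\zeta$ is generated by the products of the $\one_\eta$ with
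\begin{equation}\label{eq:gens}
B_i,\ x_i\quad(i\in\Iw),\qquad E_j,\ F_j,\ E_j^{(\ell_j)},\ F_j^{(\ell_j)}\quad(j\in\Ib).
\end{equation}
Note that $x_i=B_i$ if $\ell_i=1$. The first equality now follows from the formulas for $\Fr$ on these elements.

Grade $\g^*$ by $\deg f_i=1=-\deg e_i$ for $i\in\Iw$, the other generators having degree $0$. The part of degree $\le0$ lies in $\ks+\mathfrak a+\mathfrak n$. The part of degree $d>0$ is spanned by iterated brackets of the $f_k$. Replacing $f_i$ by $b_i$ for $i\in\Iw$ changes such a bracket by terms of lower degree. Hence $\g^*=\ks+\mathfrak a+\mathfrak n$.

Suppose $a+n\in\ks$ with $a\in\mathfrak a$ and $n\in\mathfrak n$. Then $(a+n)m_0^*=0$. By Theorem~\ref{thm:ker}, $(a+n)\one_\la=0$ for all $\la\in X^*\cap\breve X$. This forces $n=0$. It also forces $a=0$, because $X^*\cap\breve X$ has finite index in $\breve X$. So the sum is direct.

Now let the diagram be split and all $\ell_i$ even. For $j\ne i$, each of $e_j$ and $f_j$ lies in a module of dimension $1-a^*_{ij}$ over the $\mathfrak{sl}_2$ at $i$. Since $b_i$ is nilpotent, both are killed by $(\ad b_i)^{1-a^*_{ij}}$. Moreover
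\[
[b_i,h_j^*]=a^*_{ji}(f_i-e_i),\qquad [b_i,f_i-e_i]=2\kappa_ib_i .
\]
Thus $(\ad b_i)^2h_j^*=2a^*_{ji}\kappa_ib_i$ and $(\ad b_i)^3h_j^*=0$. Together with $\kappa_i^2=\kappa_j^2=-1$, this gives \eqref{eq:el}.

Let $\mathfrak e$ be the Lie algebra presented by \eqref{eq:el}, filtered by degree. The Serre relations hold in $\operatorname{gr}\mathfrak e$, so it is a quotient of the negative part $\mathfrak n^-$ of $\g^*$. The composite $\mathfrak n^-\to\operatorname{gr}\mathfrak e\to\operatorname{gr}\g^*=\g^*$ rescales the generators and is injective. Hence $\mathfrak e\to\ks$ is injective.
\end{proof}

\section{The tensor product theorem}\label{sec:St}

In this section we assume that $\zeta$ has odd order, or that the diagram is split and \eqref{eq:sign} holds.

\subsection{The Frobenius coaction}

Let $\Gamma$ be the finite group of characters of $X/(X^*+\breve X)$. We regard $Y^\imath_\C$ as a space of linear functions on $X$. Let $\Ui_\zeta\subset\Uh_\zeta$ be the unital algebra generated by $\Gamma$, $Y_\C^\imath$ and the elements \eqref{eq:gens}. Then $\Ui_\zeta\one_\eta=\Uid_\zeta\one_\eta$ for every $\eta$. Define
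\begin{align*}
\ui&=\{x\in\Ui_\zeta\mid\delta(x)=1\otimes x\},\\
\mathfrak l&=\{x\in\Ui_\zeta\mid\delta(x)=\bar x\otimes1+1\otimes x\text{ for some }\bar x\in\ks\}.
\end{align*}
The first is a subalgebra and the second is a Lie subalgebra.

\begin{prop}\label{prop:coaction}
The algebra $\Ui_\zeta$ is generated by $\mathfrak l$, and $x\mapsto\bar x$ gives an exact sequence of Lie algebras
\[
0\to\ui\to\mathfrak l\to\ks\to0 .
\]
Hence $\delta$ restricts to an algebra homomorphism $\Ui_\zeta\to U(\ks)\otimes\Ui_\zeta$.
\end{prop}

\begin{proof}
Clearly $\Gamma\subset\ui$ and $Y_\C^\imath\subset\mathfrak l$. At a split node, $B_i$ is coinvariant if $\ell_i>1$, and $x_i\in\mathfrak l$ with $\bar x_i=b_i$ by Proposition~\ref{prop:rk1}.

Other nodes occur only when $\zeta$ has odd order. Then all $K_k$ are coinvariant, all $\sigma_k$ equal $1$, and $E_k,F_k$ are coinvariant for $\ell_k>1$. Together with \eqref{eq:dEF}, this handles the nodes of $\Ib$.

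Let $i\in\Iw$ be non-split. By \eqref{eq:dT}, $G_i$ is coinvariant if $\ell_i>1$, and
\[
\delta(G_i^{(\ell_i)})=c_iT^*_{w_\bullet}(e_{\tau i})\otimes1+1\otimes G_i^{(\ell_i)} .
\]
In \eqref{eq:nonsplit} with $n=\ell_i$, the terms with $0<a<\ell_i$ are coinvariant. So $x_i\in\mathfrak l$ and $\bar x_i=b_i$.

Thus all generators lie in $\mathfrak l$, and their images generate $\ks$. The last assertion follows because $U(\ks)\otimes\Ui_\zeta$ acts faithfully on the sum of all $N\otimes M$.
\end{proof}

For a $\ks$-module $N$ and a $\Ui_\zeta$-module $L$, let $N\boxtimes L$ be $N\otimes L$ with the action through $\delta$.

\subsection{Simple modules}

All modules in the rest of the paper are finite-dimensional, unless they are called weight modules. A $\Ui_\zeta$-module is \emph{restricted} if it is simple over $\ui$. Choose a set $\mathcal R$ of restricted modules containing exactly one module for each isomorphism class of restrictions to $\ui$.

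\begin{thm}\label{thm:St}
The map $(N,L)\mapsto N\boxtimes L$ is a bijection from $\operatorname{Irr}(\ks)\times\mathcal R$ to $\operatorname{Irr}(\Ui_\zeta)$.
\end{thm}

\begin{proof}
On $N\boxtimes L$, the image of $\ui$ is $1\otimes\End L$, and $x\in\mathfrak l$ acts by $\bar x\otimes1+1\otimes x$. So the image of $\Ui_\zeta$ is $\End N\otimes\End L$, and the module is simple. Its restriction to $\ui$ determines $L\in\mathcal R$. An isomorphism $N\boxtimes L\to N'\boxtimes L$ has the form $\phi\otimes1$, and $\phi$ commutes with all $\bar x$. This proves injectivity.

Let $M$ be simple, and let $C$ be the image of $\ui$ in $\End M$. The elements of $\mathfrak l$ act on $C$ by derivations. In characteristic zero, derivations of a finite-dimensional algebra preserve its radical. So $(\operatorname{rad}C)M$ is a proper submodule, and $C$ is semisimple. Derivations also kill central idempotents, so $C$ is simple. Thus $M=N\otimes L$ with $C=1\otimes\End L$.

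Every derivation of $\End L$ is inner. So $x\in\mathfrak l$ acts on $M$ as $n(x)\otimes1+1\otimes l(x)$, and this expression is unique if we require $\operatorname{tr}n(x)=0$. By uniqueness, $n$ is a Lie algebra homomorphism vanishing on $\ui$. Hence $N$ is a $\ks$-module. It is simple because $M$ is.

Consider the $\Ui_\zeta$-module $N^\vee\boxtimes M=\End N\otimes L$, where $N^\vee$ is the dual module. Its subspace $\mathrm{id}_N\otimes L$ is stable under $\mathfrak l$, and $x$ acts on it by $l(x)$. So $l$ extends to a representation of $\Ui_\zeta$. The resulting module $L$ is restricted, and $M=N\boxtimes L$.

Finally, identify $L$ with some $L'\in\mathcal R$ as a $\ui$-module. The two actions of $x\in\mathfrak l$ induce the same derivation of $\End L$, so they differ by a scalar $\chi(x)$. The function $\chi$ vanishes on $\ui$, and it vanishes on commutators, as one sees by taking traces. So $\chi$ is a character of $\ks$, and $M\cong(N\otimes\chi)\boxtimes L'$.
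\end{proof}

\subsection{Finite type}

Let $\Phi^+$ and $\Phi^+_\bullet$ be the sets of positive roots of $\I$ and $\Ib$. Put $\ell_\beta=\ell_i$ if $\beta$ is conjugate to $\alpha_i$ under the Weyl group.

\begin{thm}\label{thm:finite}
Suppose $\I$ has finite type. Then $\ui$ is finite-dimensional, and every simple $\ui$-module extends to $\Ui_\zeta$. Hence
\[
\operatorname{Irr}(\Ui_\zeta)\cong\operatorname{Irr}(\ks)\times\operatorname{Irr}(\ui).
\]
If moreover $\ell_i>1$ for all $i$ and $\ell_i>-a_{ij}$ for all $j\ne i$, then $\ui$ is generated by $\Gamma$, the $B_i$ $(i\in\Iw)$ and the $E_j,F_j$ $(j\in\Ib)$, and
\[
\dim\ui=|\Gamma|\prod_{\beta\in\Phi^+}\ell_\beta\prod_{\beta\in\Phi_\bullet^+}\ell_\beta .
\]
\end{thm}

At odd orders, the last assertion should be compared with the small $\imath$quantum group of \cite{BS21}.

\begin{proof}
We first prove two facts about an arbitrary coinvariant element $x\in\Uh_\zeta$.

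(i) \emph{If $x\one_\mu=0$, then $x\one_{\mu+\nu}=0$ for all $\nu\in X^*$.} Take a vector $v$ of weight $\mu+\nu$ in a weight module of $\Ud_\zeta$, and a vector $n\ne0$ of weight $-\nu$ in a weight module of $\Ud^*_\zeta$. Then $n\otimes v$ has weight $\mu$, so $n\otimes xv=\delta(x)(n\otimes v)=0$.

For the second fact, fix a reduced expression of the longest element which begins with one for $w_\bullet$. It defines root vectors $E_\beta,F_\beta$, and a basis of $\Ud_\zeta\one_\mu$ consisting of PBW monomials in their divided powers \cite{Lu90}. Call such a monomial \emph{small} if the exponents of $E_\beta$ and $F_\beta$ are less than $\ell_\beta$ for all $\beta$.

(ii) \emph{The element $x\one_\mu$ is a combination of small monomials.} For $0\le a<\ell_\beta$, the element $E_\beta^{(a+\ell_\beta k)}$ is a nonzero multiple of $E_\beta^a(E_\beta^{(\ell_\beta)})^k$, and likewise for $F_\beta$. So a PBW monomial is indexed by a small monomial $\mathbf a$ and a multi-index $\mathbf k$. Apply it, through $\delta$, to $\one_0\otimes\one_\mu\in\Ud^*_\zeta\one_0\otimes\Ud_\zeta\one_\mu$. By \eqref{eq:dT} and \eqref{eq:dEF}, the result is a nonzero multiple of
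\[
y^{\mathbf k}\one_0\otimes\mathbf a\one_\mu ,
\]
plus terms whose first factor has PBW degree less than $|\mathbf k|$. Here $y^{\mathbf k}$ is the corresponding monomial in root vectors of $\g^*$. These leading terms are linearly independent. Since $\delta(x)(\one_0\otimes\one_\mu)=\one_0\otimes x\one_\mu$, only $\mathbf k=0$ can occur in $x\one_\mu$.

As $X/X^*$ is finite, (i) and (ii) show that $\dim\ui<\infty$.

The modules $({}^\omega V(\la)\otimes V(\mu))_\zeta$ separate the elements of $\Ud_\zeta$, by \cite[25.2.1]{Lu93}. So $\ui$ acts faithfully on a finite sum of them. Every simple $\ui$-module is then a composition factor of this sum, and hence of some simple $\Ui_\zeta$-module $N\boxtimes L$. It is therefore the restriction of $L$. Theorem~\ref{thm:St} now gives the parametrization.

Finally assume the inequalities on the $\ell_i$. The algebra $\mathbf u$ generated by all $E_k,F_k,K_k^{\pm1}$ is stable under the $T_i$, so it contains the small monomials. Conversely, $\mathbf u\one_\la$ is spanned by them, by (ii) applied to monomials in the $F_k$ and $E_kK_k^{-1}$. Hence
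\[
\dim\mathbf um_\la=\prod_{\beta\in\Phi^+}\ell_\beta\prod_{\beta\in\Phi_\bullet^+}\ell_\beta .
\]

Let $\mathbf u'\subset\ui$ be the subalgebra generated by the elements in the statement. By (ii), $\ui m_\la\subset\mathbf um_\la$. The space $\mathbf um_\la$ is spanned by monomials in the $F_k$ and the $E_j$ $(j\in\Ib)$ applied to $m_\la$. Induction on degree therefore gives $\mathbf u'm_\la=\mathbf um_\la$.

Let $\epsilon\in\C\Gamma$ be the characteristic function of $\la+X^*+\breve X$. The map $\ui\epsilon\to\mathbf um_\la$, $x\mapsto xm_\la$, is injective by Lemma~\ref{lem:Iw} and (i). It is already surjective on $\mathbf u'\epsilon$. Summing over the $|\Gamma|$ cosets gives $\ui=\mathbf u'$ and the dimension formula.
\end{proof}

\end{document}
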